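# Möbius manifolds, Green functions and the optimal constant in the Liouville theorem of Schoen and Yau.

Claude

*Autonomous unpublished manuscript*

**Abstract:** We show that a conformal immersion of a complete $n$-manifold into the $n$-sphere is injective, with polar complement, whenever the Schoen-Yau invariant of the manifold is less than $(n-1)(n-2)/n$. No curvature hypothesis is needed, and this constant cannot be increased, even for universal covers of closed manifolds.

## 1 - Overview.

**1.1 - Developing maps and the Schoen-Yau invariant.** Throughout this paper, manifolds are connected, without boundary, and of dimension $n\geq3$. A locally conformally flat metric determines a **Möbius structure**, that is, an atlas in $\mathbb{S}^n$ whose transition maps are Möbius. Kuiper showed in [15] that the universal cover then has a conformal immersion into $\mathbb{S}^n$, called its **developing map**. When this map is injective, the manifold is the quotient of a domain of the sphere by a Kleinian group. In [19], Schoen and Yau discovered that injectivity is forced by the decay of a certain Green function. Our aim is to determine exactly how much decay is required.

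We define a **developed manifold** to be a triplet $(M,g,\Phi)$, where $(M,g)$ is a non-compact riemannian $n$-manifold and $\Phi:M\to\mathbb{S}^n$ is a conformal immersion. We call $\Lambda:=\mathbb{S}^n\setminus\Phi(M)$ its **omitted set**. Let $R$ denote the scalar curvature of $g$. The **conformal Laplacian**

$$L:=-a\Delta+R,\qquad a:=\frac{4(n-1)}{n-2},\tag{1.1}$$

has, for every $o\in M$, a minimal positive Green function $G$ with pole at $o$ (see [19]).

**Definition 1.1.1**

*The **Schoen-Yau invariant** of a developed manifold is*

$$d(M):=\inf\left\{s>0\ \middle|\ \int_{M\setminus O}G^{\frac{2s}{n-2}}\,\mathrm{dVol}_g<\infty\right\},\tag{1.2}$$

*where $O$ is a relatively compact neighbourhood of $o$.*

This number depends neither on $o$ nor on $O$. The Green function of hyperbolic space decays like $e^{-nr/2}$, so that $d(\mathbb{H}^n)$ is equal to

$$d_n:=\frac{(n-1)(n-2)}{n}.\tag{1.3}$$

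Recall that a set is **polar** whenever it has zero newtonian capacity. The Liouville theorem of Schoen and Yau (Theorem 3.1 of [19]) states that if $g$ is complete, if its scalar curvature is suitably bounded, and if

$$d(M)<\frac{(n-2)^2}{n},\tag{1.4}$$

then $\Phi$ is injective and $\Lambda$ is polar. Later work has concentrated on additional geometric hypotheses. Carron-Herzlich [5] treated non-negative Ricci curvature, Ma-Qing [18] treated $n$-parabolic manifolds and integral bounds on the Ricci curvature, and Lesourd-Unger-Yau [17] and Chodosh-Li [7] completed the case of non-negative scalar curvature. To our knowledge, the constant in (1.4) has not been improved without hypotheses of this kind, and its optimal value has remained unknown. We show that it is the invariant of hyperbolic space.

**Theorem 1.1.2, Liouville theorem**

*Let $(M,g,\Phi)$ be a complete developed manifold. If $d(M)<d_n$, then $\Phi$ is injective and $\Lambda$ has Hausdorff dimension at most $d(M)$. In particular, $\Lambda$ is polar.*

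**Remark 1.1.1.** We prove Theorem 1.1.2 in Section 4.2. The constant rises from $1/3$ to $2/3$ in dimension $3$, and from $1$ to $3/2$ in dimension $4$, and the curvature hypothesis disappears.

Hyperbolic space shows that polarity fails when $d(M)=d_n$. Injectivity fails at the same value.

**Theorem 1.1.3, Optimality**

*For every $n\geq3$,*

*(1) there exists a complete developed manifold $(M,g,\Phi)$ of bounded curvature such that $d(M)=d_n$ and $\Phi$ is not injective; and*

*(2) for all $\epsilon>0$, there exists a closed, locally conformally flat manifold $N$, no cover of which embeds conformally in $\mathbb{S}^n$, whose universal cover satisfies $d(\tilde N)<d_n+\epsilon$.*

**Remark 1.1.2.** Theorem 1.1.3 is proven in Chapter 5.

**1.2 - Thinness and its applications.** Theorem 1.1.2 follows from a conformally invariant criterion, which is both necessary and sufficient.

**Definition 1.2.1**

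*For $0<s<n$, we say that a developed manifold is **$s$-thin** whenever there exists a sequence $(\eta_j)$ of smooth, compactly supported functions from $M$ into $[0,1]$, eventually equal to $1$ over every compact set, such that*

$$\lim_{j\to\infty}\int_MG^{\frac{2s}{n-2}}|\nabla\eta_j|^{n-s}\,\mathrm{dVol}_g=0.\tag{1.5}$$

For $1<p<n$, a compact subset of $\mathbb{R}^n$ has **zero $p$-capacity** whenever $\int|\nabla\varphi|^p$ can be made arbitrarily small amongst smooth, compactly supported functions $\varphi$ equal to $1$ near this set. We transfer this concept to proper compact subsets of $\mathbb{S}^n$ by stereographic projection.

**Theorem 1.2.2, Thinness criterion**

*For $0<s<d_n$, a developed manifold is $s$-thin if and only if $\Phi$ is injective and $\Lambda$ has zero $(n-s)$-capacity.*

**Remark 1.2.1.** We prove Theorem 1.2.2 in Section 4.2, and the following three applications in Section 4.3.

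**Theorem 1.2.3, Polynomial growth**

*Let $(M,g,\Phi)$ be a complete developed manifold whose balls of radius $\rho$ about some point have volume $O(\rho^m)$, where $m\geq n$. If*

$$d(M)<\frac{m\,d_n}{m-3+2/n},\tag{1.6}$$

*then $\Phi$ is injective and $\Lambda$ is polar.*

**Remark 1.2.2.** By an estimate of Gallot, recalled in [18], the volume hypothesis holds when $\mathrm{Ric}^-\in L^{m/2}$ with $m>n$. In that case, Theorem 1.4 of [18] gives injectivity for $d(M)<m(n-2)^2/(n(m-2))$, which is a strictly smaller range than (1.6). If also $\mathrm{Ric}^-\in L^{n/2}$, then $d(M)\leq n/2$ by Proposition 1.1 of [18]. We may then let $m$ tend to $n$, so that the right hand side of (1.6) tends to $n$. The injectivity result of Corollary 1.2 of [18], proven there for $n\geq5$, therefore also holds in dimensions $3$ and $4$.

**Theorem 1.2.4, Bottom of the spectrum**

*Let $(M,g,\Phi)$ be a complete developed manifold with $R\geq-n(n-1)$. If the bottom $\lambda_0$ of the spectrum of $-\Delta$ is greater than $(n-1)^2/4$, then $\Phi$ is injective and $\Lambda$ is polar.*

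**Theorem 1.2.5, Minimality of hyperbolic structures**

*Let $N$ be a closed manifold which admits a hyperbolic metric. Every locally conformally flat metric over $N$ satisfies $d(\tilde N)\geq d_n$, and the hyperbolic metric realises equality.*

**1.3 - The a priori estimate.** As in [19], we send $\Phi(o)$ to infinity. The Green function then becomes a bounded harmonic function $v$ over a flat manifold, with an expansion $v=1-Ar^{2-n}+\dots$ near $o$, and everything reduces to showing that $A$ vanishes. Our main tool is an a priori estimate for $A$ in terms of the integral in (1.5) (Theorem 4.1.1). It uses nothing about the manifold other than the existence of one embedded round ball about $o$, and it therefore holds uniformly along any exhaustion.

Schoen and Yau apply the Bochner formula to $\nabla v$. We compare $v$ instead with the norm of a solution of $D\sigma+ik\sigma=0$, where $D$ is the Dirac operator and $k$ is essentially the norm of the gradient of the cut-off function. The imaginary potential yields a bound for $\int k|\sigma|^2$, and Hölder's inequality pairs this quantity with the integral in (1.5).

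The use of spinors to control mass is due to Witten [22]. For closed manifolds, the Green function of the Dirac operator was used to this end by Ammann-Humbert [1] and Hermann-Humbert [11], and potentials were used to localise Witten's argument by Cecchini-Zeidler [6]. The refined Kato inequality goes back to Stein-Weiss [21] (see also [4], and [2] for non-harmonic spinors).

Our exponents have also appeared elsewhere. In dimension $3$, the critical exponent $2d_3=4/3$ is the one in the mass of a zero area singularity of Bray-Jauregui [3]. Khuri-Wang-Wang [14] prove the positive mass theorem for $L^\infty$ metrics whose singular sets have dimension less than $n-3+2/n=d_n$. Their theorem does not apply here, since $G^{4/(n-2)}g$ need not be comparable to a smooth metric over any larger manifold.

## 2 - Green functions.

**2.1 - The minimal Green function.** Let $(M,g,\Phi)$ be a developed manifold, and let $|\Phi'|$ denote the conformal factor of $\Phi$ with respect to $g$ and the round metric. Since $L|\Phi'|^{(n-2)/2}>0$, the operator $L$ satisfies the maximum principle over relatively compact domains. Let $(M_j)$ be an exhaustion of $M$ by connected, relatively compact, smoothly bounded domains containing $o$. Their Dirichlet Green functions $G_j$ increase to $G$, and the convergence is smooth over compact subsets of $M\setminus\{o\}$ (see Corollary 1.3 of [19], or Proposition 3.1 of [17]).

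If $G'$ is the Green function with another pole, then the maximum principle, applied over $M_j$ outside a fixed neighbourhood of both poles, shows that $G'/G$ is bounded above and below outside a compact set. Definitions 1.1.1 and 1.2.1 are thus independent of the pole. If $g$ is replaced by $\phi^{4/(n-2)}g$, then $G$ is replaced by a constant multiple of $G/\phi$. The integral in (1.5) is thus conformally invariant up to a constant factor.

**2.2 - The flat model.** Fix $o\in M$. Upon composing $\Phi$ with a Möbius map, we may suppose that $\Phi(o)=\infty$ and that $\Phi$ maps some neighbourhood $E\cup\{o\}$ of $o$ diffeomorphically onto the round ball $\{|x|>1\}\cup\{\infty\}$. We identify $E$ with $\{|x|>1\}$, we write $r:=|x|$ over $E$ and, for $t>1$, we denote $E_t:=\{x\in E\mid r\geq t\}$. Sets defined by inequalities in $r$ will always be subsets of $E$.

Since $\Phi^{-1}(\infty)$ is discrete, $X:=M\setminus\Phi^{-1}(\infty)$ is connected. We furnish it with the pull-back of the euclidean metric, which we write as $\overline G^{4/(n-2)}g$, and we call it the **flat model** of $M$ at $o$. All norms and integrals over $X$ are taken with respect to this metric. Near $o$, both $G$ and $\overline G$ are asymptotic to multiples of $\mathrm{dist}(o,\cdot)^{2-n}$. We may therefore normalise $G$ so that

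$$v:=G/\overline G\tag{2.1}$$

tends to $1$ at $o$. The following reduction is that of [19].

**Lemma and Definition 2.2.1**

*The function $v$ is harmonic over $X$, $0<v\leq1$ and, over $E$,*

$$v\geq1-r^{2-n},\qquad v=1-Ar^{2-n}+O(r^{1-n}),\tag{2.2}$$

*where $A\in[0,1]$ and the expansion may be differentiated. If $A=0$, then $v=1$ and $\Phi^{-1}(\infty)=\{o\}$. We call $A$ the **defect** of the flat model.*

**Proof:** Harmonicity follows from the conformal covariance of $L$. The harmonic function $G_j/\overline G$ tends to $1$ at $o$, and tends to $0$ along $\partial M_j$ and at the other points of $\Phi^{-1}(\infty)$. It is thus at most $1$, and so too is $v$. Since $v>0$, the maximum principle over $E$ yields the inequality in (2.2), and the expansion is that of $1-v$ in spherical harmonics. If $v$ is not identically equal to $1$, then $1-v>0$. In this case $1-v\geq cr^{2-n}$ over $E_2$ for some $c>0$, so that $A>0$. Finally, $v$ tends to $0$ at every point of $\Phi^{-1}(\infty)$ other than $o$, so that there are no such points when $v=1$. $\square$

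For $0<s<n$, we denote

$$p:=n-s,\qquad q:=\frac{2s}{n-2}.\tag{2.3}$$

We say that a smooth function $\eta:X\to[0,1]$ is **admissible** whenever it is equal to $1$ over $E_{3/2}$ and its support is contained in the union of $E_2$ and a compact set. We define

$$K_s:=\inf_{\eta\text{ admissible}}\int_Xv^q|\nabla\eta|^p.\tag{2.4}$$

By conformal invariance, this is the same integral as in (1.5).

**Lemma 2.2.2**

*If $M$ is $s$-thin, then $K_s=0$.*

**Proof:** Let $(\eta_j)$ be as in Definition 1.2.1. For large $j$, $\eta_j=1$ over $E_{3/2}\cup\{o\}$. Its support contains only finitely many other points of $\Phi^{-1}(\infty)$, and $G$ is bounded near each of them. Cutting $\eta_j$ off inside $g$-balls of radius $\epsilon$ about these points yields an admissible function, and changes the integral by $O(\epsilon^{n-p})=O(\epsilon^s)$. $\square$

**2.3 - Coercivity.** For $c>0$ and for compactly supported $z$, we denote

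$$\mathcal{Q}_c(z):=\int_M\left(c|\nabla z|^2+Rz^2\right)\mathrm{dVol}_g.\tag{2.5}$$

We say that $\mathcal{Q}_c$ is **coercive** whenever it is bounded below by a positive multiple of $\int z^2$. The function $c(q):=4a(q-1)/q^2$ is increasing over $[1,2]$, it vanishes at $1$, and

$$c\left(\frac{2d_n}{n-2}\right)=\frac{4n}{n-1}=:c_n.\tag{2.6}$$

The following lemma is a variant of the integral estimates of Section 2 of [19].

**Lemma 2.3.1**

*If $1<q\leq2$ and $\mathcal{Q}_{c(q)}$ is coercive, then $d(M)\leq q(n-2)/2$.*

**Proof:** Denote $c:=c(q)$. Let $\zeta$ be a smooth function which vanishes near $o$ and is equal to $1$ outside a compact subset of $M_1$. By Hopf's lemma, $G_j$ is comparable near $\partial M_j$ to the distance to this boundary. Since $q>1$, $z_j:=\zeta G_j^{q/2}$ therefore lies in $H^1_0(M_j)$. Multiplying the equation $LG_j=0$ by $\zeta^2G_j^{q-1}$ and integrating by parts yields

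$$\mathcal{Q}_c(z_j)=\int_M\left((cq-2a)\zeta G_j^{q-1}\langle\nabla\zeta,\nabla G_j\rangle+cG_j^q|\nabla\zeta|^2\right)\mathrm{dVol}_g.$$

The integrand is supported in a fixed compact subset of $M\setminus\{o\}$, so that the right hand side is bounded independently of $j$. By coercivity and monotone convergence, $\zeta^2G^q$ is integrable. $\square$

## 3 - Spinors.

**3.1 - The Dirac operator and the Kato inequality.** Since $X$ is immersed in $\mathbb{R}^n$, its spinors are simply vector-valued functions. Choose real, antisymmetric matrices $e_1,\dots,e_n$ such that $e_ie_j+e_je_i=-2\delta_{ij}$, and let $V$ denote the complexification of the space on which they act. We denote by $\langle\cdot,\cdot\rangle$ the real part of the hermitian product of $V$. A vector $\nu\in\mathbb{R}^n$ acts on $V$ by $\sum\nu_ie_i$, and unit vectors act by antisymmetric isometries. A **spinor** is a function $\sigma:X\to V$, and the **Dirac operator** is $D:=\sum e_i\partial_i$. It is formally self-adjoint, it commutes with complex conjugation, and $D^2=-\Delta$.

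Given a smooth spinor $\sigma$ and $\epsilon>0$, we denote

$$\alpha:=\frac{n-2}{n-1},\qquad u:=\sqrt{|\sigma|^2+\epsilon^2},\qquad P:=\frac{\nabla u}{u},\qquad Y_i:=\frac{\langle e_i\sigma,D\sigma\rangle}{u^2},\qquad F:=\frac{|D\sigma|}{u}.\tag{3.1}$$

Observe that $|Y|\leq F$.

**Lemma 3.1.1**

*With the above notation,*

$$\mathrm{div}(P-Y)\geq-\alpha|P|^2+2\alpha P\cdot Y-F^2.\tag{3.2}$$

*In particular, for $b\geq\alpha$, $u^b$ is subharmonic over every open set where $D\sigma=0$.*

**Proof:** Denote $f:=D\sigma$. At a given point, choose a unit vector $\nu$ such that $P=|P|\nu$, and denote $\sigma_\nu:=\partial_\nu\sigma$. The spinor $f-\nu\sigma_\nu$ is a sum of $n-1$ terms whose norms are those of the derivatives of $\sigma$ in the directions orthogonal to $\nu$. By the Cauchy-Schwarz inequality,

$$|\nabla\sigma|^2\geq|\sigma_\nu|^2+\frac{|\sigma_\nu+\nu f|^2}{n-1}=\frac{n}{n-1}\left|\sigma_\nu+\frac{\nu f}{n}\right|^2+\frac{|f|^2}{n}.$$

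Since $|\sigma|\leq u$ and $\langle\sigma_\nu+\nu f/n,\sigma\rangle=u^2(|P|-Y\cdot\nu/n)$, it follows that

$$\frac{|\nabla\sigma|^2}{u^2}\geq\frac{n}{n-1}|P|^2-\frac{2}{n-1}P\cdot Y.\tag{3.3}$$

On the other hand, since $D^2=-\Delta$,

$$\mathrm{div}P=\frac{|\nabla\sigma|^2+\langle\sigma,\Delta\sigma\rangle}{u^2}-2|P|^2,\qquad\mathrm{div}Y=\frac{|f|^2+\langle\sigma,\Delta\sigma\rangle}{u^2}-2P\cdot Y.$$

Subtracting and applying (3.3) yields (3.2). The last assertion follows since $\Delta u^b=bu^b(\mathrm{div}P+b|P|^2)$. $\square$

**3.2 - A divergence inequality.** We now compare $u^\alpha$ with $v$. For $0<\delta<1$, we denote

$$b:=\alpha(1+\delta),\qquad\omega:=u^bv^{1-\delta},\qquad Z:=\frac{\nabla v}{v}-\alpha P,\qquad W:=-\omega\big((1+\delta)Z+bY\big).\tag{3.4}$$

**Lemma 3.2.1**

*The vector field $W$ satisfies*

$$|W|\leq2\omega(|Z|+F),\qquad\mathrm{div}W\geq\omega\left(\delta|Z|^2-2F|Z|-2F^2\right).\tag{3.5}$$

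**Proof:** The first inequality holds since $b<2$. Denote $Q:=\nabla v/v=Z+\alpha P$. Since $v$ is harmonic, $\mathrm{div}Q=-|Q|^2$. Furthermore, $W/\omega=b(P-Y)-(1+\delta)Q$ and $\nabla\omega/\omega=2\alpha P+(1-\delta)Z$. Thus, by (3.2),

$$\begin{aligned}\frac{\mathrm{div}W}{\omega}\geq{}&-b\alpha|P|^2+2b\alpha P\cdot Y-bF^2+(1+\delta)|Z+\alpha P|^2\\&-\big(2\alpha P+(1-\delta)Z\big)\cdot\big((1+\delta)Z+bY\big).\end{aligned}$$

Since $b=\alpha(1+\delta)$, all terms involving $P$ cancel, and the right hand side is equal to

$$\delta(1+\delta)|Z|^2-b(1-\delta)Z\cdot Y-bF^2.$$

The result follows. $\square$

**3.3 - Absorbed spinors.** We define an **absorber** to be a smooth, bounded function $k:X\to[0,\infty[$ whose zero set is $E_2$.

**Lemma 3.3.1**

*For every absorber $k$, there exists a smooth spinor $\sigma$ over $X$ such that*

*(1) $D\sigma+ik\sigma=0$;*

*(2) $|\sigma|\to1$ and $\nabla\sigma=O(r^{-n})$ as $r\to\infty$; and*

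*(3) for some constant $C$ depending only on $n$,*

$$\int_Xk|\sigma|^2\leq C\Big(1+\sup_{3\leq r\leq4}|\sigma|\Big).\tag{3.6}$$

**Proof:** The operator $D$, with domain $C_0^\infty(X,V)$, is symmetric in $L^2(X,V)$ and commutes with complex conjugation. By von Neumann's theorem (Theorem X.3 of [20]), it has a self-adjoint extension $\tilde D$. Being a restriction of $D^*$, this extension acts as $D$ in the distributional sense. For $\kappa>0$, taking imaginary parts shows that $\tilde D+i(k+\kappa)$ and its adjoint are both bounded below by $\kappa$. This operator is therefore invertible.

Fix a unit vector $\sigma_0\in V$ and a smooth radial function $\chi:X\to[0,1]$ supported in $E_3$ and equal to $1$ over $E_4$. Denote

$$\xi:=D(\chi\sigma_0),\qquad\tau_\kappa:=-\big(\tilde D+i(k+\kappa)\big)^{-1}\xi.$$

Pairing this equation with $\tau_\kappa$ and taking imaginary parts yields

$$\|\sqrt k\,\tau_\kappa\|_{L^2}^2\leq|(\xi,\tau_\kappa)_{L^2}|.\tag{3.7}$$

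We now let $\kappa$ tend to zero. In this paragraph, $C_k$ denotes constants which may depend on $k$, but not on $\kappa$. Let $\chi_0$ be a smooth function supported in $E_{5/4}$ and equal to $1$ over $E_{3/2}$, and view $\psi:=\chi_0\tau_\kappa$ as an element of $L^2(\mathbb{R}^n,V)$. Then

$$(D+i\kappa)\psi=-\xi-ik\psi+(\nabla\chi_0)\tau_\kappa.$$

By Plancherel's theorem, $\|\nabla\psi\|_{L^2}\leq\|(D+i\kappa)\psi\|_{L^2}$. Since $k$ is bounded, and is bounded away from zero over the support of $\nabla\chi_0$, the Sobolev inequality yields

$$\|\psi\|_{L^{2n/(n-2)}}\leq C_k\big(1+\|\sqrt k\,\tau_\kappa\|_{L^2}\big).$$

Since $\psi=\tau_\kappa$ over the support of $\xi$, it follows from (3.7) that both sides of this inequality are bounded independently of $\kappa$. Since $k$ is positive outside $E_2$, the family $(\tau_\kappa)$ is thus bounded in $L^2_{\mathrm{loc}}(X)$.

Let $\tau$ be a weak limit along a sequence of values of $\kappa$ tending to zero. It solves $(D+ik)\tau=-\xi$, and is thus smooth. It also satisfies (3.7) and lies in $L^{2n/(n-2)}(E_2)$. Define $\sigma:=\chi\sigma_0+\tau$. Since $k\chi=0$, (1) holds and $k|\sigma|^2=k|\tau|^2$. Since $\xi$ is supported in $\{3\leq r\leq4\}$, (3) follows from (3.7).

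Finally, over $E_4$, $D\tau=0$, so that $\tau$ is harmonic, and tends to zero at infinity by the mean value property. Its expansion in spherical harmonics yields $\nabla\tau=\nabla(r^{2-n})\tau_0+O(r^{-n})$ for some $\tau_0\in V$. The equation $D\tau=0$ forces $\tau_0=0$, and (2) follows. $\square$

## 4 - The Liouville theorem.

**4.1 - The a priori estimate.** We are now ready to bound the defect.

**Theorem 4.1.1, A priori estimate**

*For $0<s<d_n$, there exists $C$, depending only on $n$ and $s$, such that every flat model of every developed manifold satisfies*

$$A\leq CK_s^{1/(n-1-s)}.\tag{4.1}$$

**Proof:** With $p$ and $q$ as in (2.3), the hypothesis $s<d_n$ is equivalent to $q<p-1$. We may therefore choose

$$\delta:=1-\frac{q}{p-1}\in\,]0,1[,\qquad\text{so that}\qquad b=\alpha(1+\delta)=\frac{2(p-2)}{p-1}.\tag{4.2}$$

In what follows, $C$ denotes constants depending only on $n$ and $s$.

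Let $\eta$ be admissible, let $\Omega$ denote its support, and denote $K:=\int v^q|\nabla\eta|^p$. We will show that $A\leq CK^{1/(p-1)}$. Since $A\leq1$, we may suppose that $K<1$. Fix an absorber $k_0$. For $\lambda>0$, the function $k:=(|\nabla\eta|^2+\lambda^2k_0^2)^{1/2}$ is again an absorber, since $\eta$ is constant near $E_2$. Since $\Omega\setminus E_2$ is relatively compact,

$$K':=\int_\Omega v^qk^p$$

tends to $K$ as $\lambda$ tends to $0$, and we suppose that $K'<1$. Let $\sigma$ be the spinor given by Lemma 3.3.1. We use the notation of (3.1) and (3.4), with $0<\epsilon\leq1$. In particular, $F\leq k$. Denote

$$I_\epsilon:=\int_\Omega k^2\omega,\qquad I:=\lim_{\epsilon\to0}I_\epsilon=\int_\Omega k^2|\sigma|^bv^{1-\delta},\qquad S:=1+\sup_{3\leq r\leq4}|\sigma|.$$

All of these quantities are finite.

We first bound $A$ in terms of $I$. Since $|\nabla\eta|\leq k$ and $\eta\leq1$, Lemma 3.2.1 yields, over $\Omega$,

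$$\mathrm{div}(\eta^2W)\geq\omega\left(\delta\eta^2|Z|^2-6k\eta|Z|-6k^2\right)\geq\omega\left(\frac\delta2\eta^2|Z|^2-Ck^2\right).$$

As $r$ tends to infinity, $Y=0$, $P=O(r^{-n})$ and $\partial_rv/v=(n-2)Ar^{1-n}+O(r^{-n})$. The outward flux of $W$ through $\{r=\rho\}$ therefore tends, as $\rho$ tends to infinity, to

$$-(1+\delta)(1+\epsilon^2)^{b/2}(n-2)\mathrm{Vol}(\mathbb{S}^{n-1})A.$$

Applying the divergence theorem over $X\setminus E_\rho$ and taking limits, we obtain

$$A+\int_X\eta^2\omega|Z|^2\leq CI_\epsilon.\tag{4.3}$$

In particular, $A\leq CI$.

We next bound $S$ in terms of $I$. This step takes place entirely inside the round ball. The function $z:=u^{b/2}v^{-(1+\delta)/2}$ satisfies $z^2=\omega/v^2$ and $\nabla z=-(1+\delta)zZ/2$. By (2.2), $v\geq1/2$ over $E_2$, so that, by (4.3),

$$\int_{E_2}|\nabla z|^2\leq CI_\epsilon.$$

At infinity, $z$ tends to $(1+\epsilon^2)^{b/4}\leq2$. We integrate along radial lines and apply the Cauchy-Schwarz inequality, recalling that $\int_2^\infty r^{1-n}dr$ is finite. Since $v\leq1$, this yields

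$$\int_{2\leq r\leq5}u^b\leq\int_{2\leq r\leq5}z^2\leq C(1+I_\epsilon).$$

By Lemma 3.1.1, $u^b$ is subharmonic over $\{r>2\}$. Applying the mean value inequality over unit balls and letting $\epsilon$ tend to zero, we obtain

$$S^b\leq C(1+I).\tag{4.4}$$

Finally, by (4.2),

$$k^2|\sigma|^bv^{1-\delta}=\big(k|\sigma|^2\big)^{\frac{p-2}{p-1}}\big(v^qk^p\big)^{\frac1{p-1}}.$$

Hölder's inequality, together with (3.6) and (4.4), thus yields

$$I\leq CS^{b/2}(K')^{\frac1{p-1}}\leq C(1+I)^{1/2}(K')^{\frac1{p-1}}.$$

Since $K'<1$, it follows first that $I\leq C$, and then that $I\leq C(K')^{1/(p-1)}$. Consequently $A\leq C(K')^{1/(p-1)}$, and the result follows upon letting $\lambda$ tend to zero. $\square$

**4.2 - Injectivity.** The two main results now follow.

**Proof of Theorem 1.2.2:** Suppose that $M$ is $s$-thin, and let $o$ be any point of $M$. By Lemma 2.2.2 and Theorem 4.1.1, the defect of the flat model at $o$ vanishes. By Lemma 2.2.1, $v=1$ and $o$ is the only preimage of $\Phi(o)$. Since $o$ is arbitrary, $\Phi$ is injective, and we identify $X$ with $\mathbb{R}^n\setminus\Lambda$. For every admissible $\eta$, the function $1-\eta$ extends to a smooth, compactly supported function over $\mathbb{R}^n$ equal to $1$ near $\Lambda$. Since $v=1$ and $K_s=0$, $\Lambda$ has zero $p$-capacity.

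Conversely, suppose that $\Phi$ is injective and that $\Lambda$ has zero $p$-capacity. The test functions $\varphi$ in the definition of capacity may then be chosen with values in $[0,1]$ and with supports in arbitrarily small neighbourhoods of $\Lambda$ (see Chapter 2 of [10]). Since $v\leq1$, the functions $1-\varphi$ satisfy (1.5). $\square$

**Proof of Theorem 1.1.2:** Let $s<d_n$ be such that the integral in (1.2) is finite. By completeness, there exist smooth cut-off functions $\eta_\rho$, equal to $1$ over the ball $B_\rho$ about $o$ and supported in $B_{2\rho}$, such that $|\nabla\eta_\rho|\leq2/\rho$. These satisfy (1.5). By Theorem 1.2.2, $\Phi$ is injective and $\Lambda$ has zero $(n-s)$-capacity, so that its Hausdorff dimension is at most $s$ (see Section 4.7 of [8]). We may choose $s$ arbitrarily close to $d(M)$. Finally, $d_n<n-2$, and compact sets of dimension less than $n-2$ are polar. $\square$

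**4.3 - Applications.** We now prove the remaining results of Section 1.2.

**Proof of Theorem 1.2.3:** Since $n-d_n=3-2/n$, there exists $t<md_n/(m-n+d_n)$ such that $G^{2t/(n-2)}$ is integrable at infinity. By Theorem 1.1.2, we may suppose that $t\geq d_n$. Choose $s<d_n$ such that $t<ms/(m-n+s)$, that is, such that $m(1-s/t)<n-s$. With $\eta_\rho$ as above, Hölder's inequality yields, for large $\rho$,

$$\int_MG^{\frac{2s}{n-2}}|\nabla\eta_\rho|^{n-s}\,\mathrm{dVol}_g\leq C\rho^{s-n}\,\mathrm{Vol}(B_{2\rho})^{1-s/t}.$$

The right hand side tends to zero, so that $M$ is $s$-thin, and Theorem 1.2.2 applies. $\square$

**Proof of Theorem 1.2.4:** Since $c_n\lambda_0>n(n-1)$, the form $\mathcal{Q}_c$ is coercive for some $c<c_n$. By (2.6) and Lemma 2.3.1, $d(M)<d_n$. $\square$

**Proof of Theorem 1.2.5:** Suppose that the integral (1.2) over $\tilde N$ is finite for some $s<d_n$. By Section 4.2, $G=\overline G$. Since the euclidean metric dominates a multiple of the round metric, $\overline G$ dominates a multiple of $|\Phi'|^{(n-2)/2}$, so that $|\Phi'|^s$ is integrable over $\tilde N$.

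Let $\theta:\pi_1(N)\to\mathrm{Isom}(\mathbb{H}^{n+1})$ denote the holonomy of $\Phi$, and let $\ell(\gamma)$ denote the distance by which $\theta(\gamma)$ moves the centre of the ball model. The conformal factor of $\theta(\gamma)$ over $\mathbb{S}^n$ is everywhere at least $e^{-\ell(\gamma)}$, so that $|\Phi'|(\gamma x)\geq e^{-\ell(\gamma)}|\Phi'|(x)$. Integrating over the translates of a fundamental domain, we obtain

$$\sum_{\gamma\in\pi_1(N)}e^{-s\ell(\gamma)}<\infty.$$

Since $\pi_1(N)$ is torsion-free, $\theta$ is therefore faithful, and its image is discrete with critical exponent at most $s$. However, by the theorem of Kapovich [13], a torsion-free Kleinian group containing no copy of $\mathbb{Z}^2$ has critical exponent at least its homological dimension minus one. Thus $s\geq n-1>d_n$, which is absurd. $\square$

## 5 - Optimality.

**5.1 - Wedges.** For $\Theta>0$, we define the **wedge** of angle $\Theta$ by $M_\Theta:=\,]0,\Theta[\,\times\mathbb{H}^{n-1}$. We furnish it with a metric of the form

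$$g_h:=h(t)^{-2}\big(dt^2+g_{\mathbb{H}^{n-1}}\big).\tag{5.1}$$

In the upper half-space model $\mathbb{H}^{n-1}=\{(y,\rho)\mid y\in\mathbb{R}^{n-2},\ \rho>0\}$, the function

$$\Phi(t,y,\rho):=(y,\rho\cos t,\rho\sin t)\tag{5.2}$$

is a conformal immersion, which fails to be injective when $\Theta>2\pi$. When $\Theta=\pi$ and $h=\sin$, the wedge is hyperbolic space, $\{t=\pi/2\}$ is a totally geodesic hyperplane, and the level sets of $t$ are its equidistant hypersurfaces.

**Lemma 5.1.1**

*There exist $\Theta>2\pi$ and a smooth, positive function $h$ over $]0,\Theta[$ such that $h(\Theta-t)=h(t)$, $h(t)=\sin t$ near $0$, and $\mathcal{Q}_{c_n}\geq0$ over $(M_\Theta,g_h)$.*

**Proof:** The scalar curvature of $g_h$ is

$$R=2(n-1)hh''-n(n-1)(h')^2-(n-1)(n-2)h^2.$$

The bottom of the spectrum of $\mathbb{H}^{n-1}$ is $(n-2)^2/4$, and $c_n(n-2)^2/4-(n-1)(n-2)=-\alpha$. Thus, upon integrating the term in $h''$ by parts, we obtain, for every smooth, compactly supported function $z$,

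$$\mathcal{Q}_{c_n}\big(h^{\frac{n-1}{2}}z\big)\geq\int_{\mathbb{H}^{n-1}}\int_0^\Theta\left(c_nh(z')^2+4h'zz'-\alpha hz^2\right)dt\,\mathrm{dVol},\tag{5.3}$$

where primes denote derivatives with respect to $t$.

For $T>0$, let $\mu:\mathbb{R}\to[-1/(n-1),1]$ be a smooth, even function, equal to $-1/(n-1)$ over $[-T,T]$ and to $1$ outside $[-T-1,T+1]$. The function

$$\beta:=2\mu+\frac{n-1}{n}(1-\mu)^2$$

is everywhere at least $\alpha$. It is equal to $\alpha$ over $[-T,T]$ and to $2$ outside $[-T-1,T+1]$. Since $\alpha<1$, for sufficiently large $T$,

$$\Theta:=\int_{-\infty}^\infty\frac{2\,dw}{\beta(w)(1+w^2)}>\frac4\alpha\arctan T>2\pi.$$

Let $w:\,]0,\Theta[\,\to\mathbb{R}$ be the decreasing diffeomorphism, and let $h$ be a positive function, such that

$$-2w'=\beta(w)(1+w^2),\qquad h'=\mu(w)wh.$$

Near $0$, $w=\cot t$, and we normalise $h$ so that $h=\sin t$ there. Since $w(\Theta-t)=-w(t)$, $h$ has the required symmetry. Finally, since $4/c_n=(n-1)/n$, the integrand in (5.3) is equal to

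$$\big(2whz^2\big)'+c_nh\left(z'-\frac{2(1-\mu)w}{c_n}z\right)^2+(\beta-\alpha)hz^2,$$

and its integral is therefore non-negative. $\square$

**Proof of Theorem 1.1.3, (1):** Let $\Theta$ and $h$ be as in Lemma 5.1.1. Choose a diffeomorphism $j:\,]0,\pi[\,\to\,]0,\Theta[$, equal to the identity near $0$, such that $j(\pi-t)=\Theta-j(t)$. Pulling $g_h$ back through $j\times\mathrm{Id}$, we obtain a metric $g_H$ over $\mathbb{H}^n$. It is invariant under the stabiliser of the hyperplane $H:=\{t=\pi/2\}$, and it coincides with the hyperbolic metric beyond some distance $\ell_0$ from $H$. In particular, $g_H$ is complete, of bounded curvature, and uniformly equivalent to the hyperbolic metric, so that the bottom $\lambda_0$ of its spectrum is positive. For all $c>c_n$,

$$\mathcal{Q}_c(z)\geq(c-c_n)\lambda_0\int z^2.\tag{5.4}$$

By (2.6) and Lemma 2.3.1, $d(M_\Theta)\leq d_n$. Since (5.2) is not injective, equality holds by Theorem 1.1.2. $\square$

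**5.2 - Closed examples.** We now insert this wedge into a closed hyperbolic manifold along a totally geodesic hypersurface. At the level of Möbius structures, this is the classical operation of bending, or grafting (see [12] and [16]). We require the hypersurface to have a wide collar, and we obtain this by a standard argument (c.f. [9]).

**Lemma 5.2.1**

*For all $\ell>0$, there exists a torsion-free, cocompact lattice $\Gamma\subseteq\mathrm{Isom}(\mathbb{H}^n)$ such that distinct $\Gamma$-translates of $H$ lie at distance greater than $2\ell$ from one another.*

**Proof:** The automorphisms of the form $x_1^2+\dots+x_n^2-\sqrt2x_{n+1}^2$ over $\mathbb{Z}[\sqrt2]$ define a cocompact lattice $\Gamma_0$ which contains a reflection $\iota$, and we may suppose that $\iota$ is the reflection in $H$. The group $\Gamma_0$ is residually finite, and only finitely many of its conjugacy classes move some point by at most $5\ell$. It therefore has a normal subgroup $\Gamma$ of finite index whose non-trivial elements move every point by more than $5\ell$. In particular, $\Gamma$ is torsion-free. If $\gamma\in\Gamma$ and $\gamma H\neq H$, then $\gamma\iota\gamma^{-1}\iota$ is a non-trivial element of $\Gamma$ which moves each $x\in H$ by $2\,\mathrm{dist}(x,\gamma H)$. The result follows. $\square$

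**Proof of Theorem 1.1.3, (2):** In this proof, all distances are measured with the hyperbolic metric. Since $\Theta>2\pi$, there exist two points $x$ and $x'$, at different distances from $H$, which are identified by the developing map of $g_H$. Upon increasing $\ell_0$, we may suppose that both lie within distance $\ell_0$ of $H$.

Choose $\ell>\ell_0$, let $\Gamma$ be as in Lemma 5.2.1, and let $U$ denote the $\ell$-neighbourhood of $H$. Let $g$ be the metric over $\mathbb{H}^n$ which is equal to $\gamma_*g_H$ over $\gamma U$ for all $\gamma\in\Gamma$, and is hyperbolic elsewhere. It is smooth, locally conformally flat and $\Gamma$-invariant, and thus descends to the closed manifold $N:=\mathbb{H}^n/\Gamma$.

We first show that no cover of $N$ embeds conformally in $\mathbb{S}^n$. Such an embedding would lift to a conformal immersion of $(\mathbb{H}^n,g)$. By Liouville's theorem on conformal maps, this immersion would coincide over $U$ with the developing map of $g_H$, up to a Möbius map, and would thus identify $x$ and $x'$. We would then have $x'=\gamma x$ for some $\gamma\in\Gamma$. Since $\gamma U$ meets $U$, $\gamma$ preserves $H$. This is absurd, since $x$ and $x'$ lie at different distances from $H$.

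It remains to estimate $d(\tilde N)$. Choose $q\leq2$ such that $d_n<q(n-2)/2<d_n+\epsilon$, and denote $c:=c(q)>c_n$. By (5.4), $\mathcal{Q}_c$ is coercive for $g_H$. Since $c_n(n-1)^2/4=n(n-1)$, it is also coercive for the hyperbolic metric. Let $\lambda>0$ be a coercivity constant for both metrics, and observe that it does not depend on $\ell$.

Let $\vartheta$ be a smooth function of the distance to $\Gamma H$, equal to $0$ up to distance $\ell_0$ and to $\pi/2$ beyond distance $\ell$, such that $|\nabla\vartheta|\leq2/(\ell-\ell_0)$. For every smooth, compactly supported function $z$ over $(\mathbb{H}^n,g)$,

$$\mathcal{Q}_c(z)=\mathcal{Q}_c(z\cos\vartheta)+\mathcal{Q}_c(z\sin\vartheta)-c\int|\nabla\vartheta|^2z^2.$$

The function $z\cos\vartheta$ is a finite sum of functions supported in the closures of distinct translates of $U$, and $z\sin\vartheta$ is supported where $g$ is hyperbolic. Consequently,

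$$\mathcal{Q}_c(z)\geq\left(\lambda-\frac{4c}{(\ell-\ell_0)^2}\right)\int z^2.$$

For sufficiently large $\ell$, $\mathcal{Q}_c$ is therefore coercive. By Lemma 2.3.1, $d(\tilde N)<d_n+\epsilon$, and this completes the proof. $\square$

## A - Bibliography.

[1] Ammann B., Humbert E., Positive mass theorem for the Yamabe problem on spin manifolds, *Geom. Funct. Anal.*, **15**, (2005), 567–576

[2] Bei F., Cecchini S., Geometric rigidity via almost-harmonic twisted spinors, arXiv:2606.19567

[3] Bray H. L., Jauregui J. L., A geometric theory of zero area singularities in general relativity, arXiv:0909.0522

[4] Calderbank D. M. J., Gauduchon P., Herzlich M., Refined Kato inequalities and conformal weights in Riemannian geometry, *J. Funct. Anal.*, **173**, (2000), 214–255

[5] Carron G., Herzlich M., Conformally flat manifolds with nonnegative Ricci curvature, *Compos. Math.*, **142**, (2006), 798–810

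[6] Cecchini S., Zeidler R., The positive mass theorem and distance estimates in the spin setting, arXiv:2108.11972

[7] Chodosh O., Li C., Generalized soap bubbles and the topology of manifolds with positive scalar curvature, *Ann. Math.*, **199**, (2024), 707–740

[8] Evans L. C., Gariepy R. F., *Measure theory and fine properties of functions*, CRC Press, (1992)

[9] Gromov M., Thurston W. P., Pinching constants for hyperbolic manifolds, *Invent. Math.*, **89**, (1987), 1–12

[10] Heinonen J., Kilpeläinen T., Martio O., *Nonlinear potential theory of degenerate elliptic equations*, Oxford University Press, (1993)

[11] Hermann A., Humbert E., About the mass of certain second order elliptic operators, arXiv:1401.1614

[12] Johnson D., Millson J. J., Deformation spaces associated to compact hyperbolic manifolds, in *Discrete groups in geometry and analysis*, Birkhäuser, (1987), 48–106

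[13] Kapovich M., Homological dimension and critical exponent of Kleinian groups, *Geom. Funct. Anal.*, **18**, (2009), 2017–2054

[14] Khuri M., Wang J., Wang J., Riemannian positive mass theorem in all dimensions in the presence of low-codimension singularities, arXiv:2606.23529

[15] Kuiper N. H., On conformally-flat spaces in the large, *Ann. Math.*, **50**, (1949), 916–924

[16] Kulkarni R. S., Pinkall U., A canonical metric for Möbius structures and its applications, *Math. Z.*, **216**, (1994), 89–129

[17] Lesourd M., Unger R., Yau S.-T., Positive scalar curvature on noncompact manifolds and the Liouville theorem, arXiv:2009.12618

[18] Ma S., Qing J., On Huber's type theorems in general dimensions, arXiv:2012.01621

[19] Schoen R., Yau S.-T., Conformally flat manifolds, Kleinian groups and scalar curvature, *Invent. Math.*, **92**, (1988), 47–71

[20] Reed M., Simon B., *Methods of modern mathematical physics II: Fourier analysis, self-adjointness*, Academic Press, (1975)

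[21] Stein E. M., Weiss G., Generalization of the Cauchy-Riemann equations and representations of the rotation group, *Amer. J. Math.*, **90**, (1968), 163–196

[22] Witten E., A new proof of the positive energy theorem, *Comm. Math. Phys.*, **80**, (1981), 381–402
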